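\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}

\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\abs}[1]{\lvert {#1} \rvert}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Der}{\mathrm{Der}}
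\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\HGC}{\mathrm{HGC}}
\newcommand{\Ebar}{\overline{\mathrm{Emb}}{}_{m,n}}
\newcommand{\Efr}[1]{\mathrm{Emb}^{\mathrm{fr}}_{#1}}
\newcommand{\hq}{/\!\!/}

\numberwithin{equation}{section}

\title[Ihara brackets in the homology of the long knot space]{Ihara brackets and free Lie algebras in the homology of the long knot space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Poisson bracket on the rational homology of the space of long knots in $\R^n$, $n\ge 4$, and of long embeddings $\R^m\hookrightarrow\R^n$ of codimension at least three.
Along the vanishing line of the rational homotopy, we identify it with Ihara's bracket of derivations.
It follows that the homology contains a free Poisson algebra on infinitely many generators, although it is not free itself.
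The quadratic relations among the one-loop classes are the period polynomials of cusp forms (up to terms with more loops if $m=1$).
For $n\ge 5$, Sakai's BV-algebra of framed long knots satisfies no identity beyond the BV-axioms.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}
Budney \cite{Budney} constructed an action of the little disks operad on the space of framed long knots in $\R^n$, and proved that the long knots in $\R^3$ form a \emph{free} algebra over this operad.
For $n=3$ the Poisson (Browder) bracket on homology is therefore as rich as it can be \cite{BudneyCohen}.
How much of this freeness remains when $n\ge 4$?
A chain model for the bracket is available \cite{WillwacherKnots,FTW}, but the non-zero brackets found so far are mostly brackets with one class of low degree \cite{Sakai08,KWZ}.
Sakai \cite{SakaiBV} extended the bracket to a BV-structure, and used such an example to show that the BV-operation is non-trivial for odd $n$.
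As far as we know, even nilpotence of the bracket on the rational homotopy had not been excluded.

Our first result (Theorem~\ref{thm:main} and Corollary~\ref{cor:wheels}) computes the bracket on a part of the rational homotopy which meets every positive loop order.
It holds for long embeddings $\R^m\hookrightarrow\R^n$ with $m\ge 1$ and $n-m\ge 3$.
We construct an action of the classes of positive loop order on a free graded Lie algebra with two generators, and prove that it is faithful on the classes with at least two hairs which lie on the vanishing line.
The one-loop classes, or \emph{wheels}, act by the derivations
\[
 z\mapsto 0,\quad y\mapsto[y,\ad_z^k(y)].
\]
For even $n$ these are Ihara's derivations attached to the depth one generators $\bar{\sigma}_3,\bar{\sigma}_5,\dotsc$ of the depth-graded motivic Lie algebra \cite{Ihara,Brown}.
For odd $n$ they are the analogues with $y$ odd.

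Our second result answers the question above.
Any two of the wheel classes $\omega_k$ of \S\ref{ss:wheels} generate a free Lie algebra, and so do explicit infinite families of them (Theorem~\ref{thm:free}).
Thus the rational homology of the knot space contains that of the double loop space of an infinite wedge of spheres.
On the other hand the knot space is never a free double loop space (Proposition~\ref{prop:notfree}), and the quadratic relations among all the wheels correspond to cusp forms for $\mathit{SL}_2(\Z)$ (Theorem~\ref{thm:cusp}).
As an application, every non-zero operation of the BV-operad acts non-trivially on Sakai's BV-algebra, for every $n\ge 5$ (Theorem~\ref{thm:BV}).

There are two restrictions.
For $m=1$ the relations among wheels are obtained only modulo higher loop order; for $m\ge 2$ they are exact.
Also, we compute with the operadic delooping.
The passage to Budney's action requires $n\ge 5$ and rests on the preprints \cite{SalvatoreTurchin,BW24}, which are used for nothing else.

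The proofs build on earlier ideas.
The $L_{\infty}$-algebra of internally connected graphs and its quotient of trees come from \v{S}evera and Willwacher \cite{SeveraWillwacher}, and \S\ref{ss:injective} adapts the zigzag by which Willwacher \cite{WillwacherGRT} compared graph cohomology with the Grothendieck--Teichm\"uller Lie algebra.
The two-loop homotopy groups were computed in \cite{CCTW}.
The closest earlier result is due to Felder \cite{Felder}, who identified a two-loop graph cohomology with the depth two part of the Grothendieck--Teichm\"uller Lie algebra; an odd version of that Lie algebra is the subject of \cite{NaefWillwacher}.
What is new here is that the bracket of the knot space is the Ihara bracket, in all loop orders.

In \S\ref{s:spaces} we recall the deloopings and their graph models, and define the wheel classes.
The action by derivations is constructed in \S\ref{s:action}.
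Free subalgebras are found in \S\ref{ss:free}, relations in \S\ref{ss:relations}, and the BV-structure is treated in \S\ref{ss:BV}.

\section{The spaces of long embeddings}\label{s:spaces}
Throughout, $m\ge 1$ and $n-m\ge 3$.
Coefficients are rational unless stated otherwise, and gradings are homological.

\subsection{Deloopings}\label{ss:deloop}
Let $\Efr{m,n}$ be the space of framed long embeddings $\R^m\hookrightarrow\R^n$, and $\Ebar$ the space of long embeddings modulo immersions.
The framed long knot space of \cite{SakaiBV} is equivalent to $\Efr{1,n}$.
We write $\calC_k$ for the little $k$-disks operad.

\begin{Def}
Let $M_{m,n}$ be the derived space of operad maps $\calC_m\to\calC_n$, based at the inclusion.
Define $\fp:=\pi_*(\Omega M_{m,n})\otimes\Q$, a graded Lie algebra under the Samelson product.
\end{Def}

\begin{thm}\label{thm:deloop}
\begin{enumerate}[(1)]
\item {\rm (\cite{DwyerHess,Turchin,BW18,DTW})}
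There are weak equivalences
\[
 \Ebar\simeq\Omega^{m+1}M_{m,n},\quad
 \Efr{m,n}\simeq\Omega^{m+1}(M_{m,n}\hq O(n)).
\]
\item {\rm (\cite[Theorem~B]{SalvatoreTurchin} and \cite{BW24})}
Let $n\ge 5$, let $\Top(n,m)\subset\Top(n)$ be the group of homeomorphisms of $\R^n$ fixing $\R^m$ pointwise, and put $V_{m,n}:=\Top(n)/\Top(n,m)$.
Then $V_{m,n}\simeq M_{m,n}$.
With Budney's action, $\Ebar$ and $\Efr{m,n}$ are equivalent as $\calC_{m+1}$-algebras to $\Omega^{m+1}V_{m,n}$ and $\Omega^{m+1}(V_{m,n}\hq O(n))$ respectively.
\end{enumerate}
\end{thm}

The rational homology of the identity component of an $(m+1)$-fold loop space is the free graded commutative algebra on its primitives.
These are the rational homotopy groups, and on them the Poisson bracket is the Samelson product up to sign \cite{Cohen}.
So $\fp$ determines the Poisson algebra of $\Ebar$, for the action given by (1) and, if $n\ge 5$, for Budney's action.

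\subsection{Hairy graphs}\label{ss:graphs}
A \emph{$k$-graph} is a finite graph with $k$ labelled \emph{external} vertices of any valence, and unlabelled \emph{internal} vertices of valence at least three.
An edge may have a free end, which is not counted as a vertex; it is then called a \emph{hair}.
Loops and multiple edges are allowed.

Each edge has degree $n-1$, each internal vertex has degree $-n$, and each free end has degree $-m$.
An orientation consists of an ordering of these objects and a direction of each edge.
Reordering changes it by the Koszul sign, and reversing an edge changes it by $(-1)^n$.
Spans of graphs are always taken modulo these rules and isomorphisms.

The differential $\delta$ is the sum of all the splittings of a vertex into two vertices joined by a new edge.
At an external vertex, this means that at least two half-edges are moved to a new internal vertex.
If a graph has $E$ edges (including hairs) and $V$ internal vertices, we call
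\[
 c:=E-V\quad\text{and}\quad e:=2V-E
\]
its \emph{complexity} and its \emph{excess}.
The differential preserves $c$ and raises $e$ by one.

\begin{Def}[\cite{AroneTurchin,FTW}]
The \emph{hairy graph complex} $\HGC_{m,n}$ is spanned by the connected $0$-graphs with at least one hair, with degrees raised by $m$.
It is a dg Lie algebra under
\begin{equation}\label{eq:graft}
 [\gamma,\Gamma]:=\gamma\circ\Gamma-(-1)^{\abs{\gamma}\abs{\Gamma}}\Gamma\circ\gamma,
\end{equation}
where $\gamma\circ\Gamma$ is the sum of all the ways to attach a free end of $\gamma$ to a vertex of $\Gamma$.
\end{Def}

The \emph{loop order} $g$ of a graph is its first Betti number.
A graph in $\HGC_{m,n}$ with $h$ free ends has $c=g+h-1$.
Each of $g$, $c$ and $e$ is additive under the bracket.
We denote by $\fg\subset\HGC_{m,n}$ the dg Lie subalgebra where $g\ge 1$.

\begin{thm}[\cite{FTW}, and \cite{WillwacherKnots} for $m=1$]\label{thm:FTW}
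The Lie algebra $\fp$ has a grading by complexity and a decreasing filtration $F^g\fp$, both compatible with the bracket, such that $\bigoplus_gF^g\fp/F^{g+1}\fp$ is isomorphic to the Lie algebra $H(\HGC_{m,n})$ graded by loop order.
If $m\ge 2$, then $\fp\cong H(\HGC_{m,n})$ as filtered Lie algebras.
\end{thm}

The filtration is needed for $m=1$ because the model of $M_{1,n}$ carries Shoikhet's $L_{\infty}$-structure, which differs from \eqref{eq:graft} by terms of higher loop order.

\subsection{Wheels}\label{ss:wheels}
The \emph{wheel} $W_h\in\fg$ is a circle with $h$ trivalent vertices, each carrying one hair.
It satisfies $\delta W_h=0$, $g=1$ and $e=0$, and has degree $h(n-m-2)+m$.
A rotation by one step and a reflection fixing a vertex act on its orientation by the signs with exponents
\[
 (n-m)(h-1)\quad\text{and}\quad
 (m+1)\lfloor(h-1)/2\rfloor+(n-1)\lfloor h/2\rfloor+nh.
\]
Put
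\[
 K:=\{k\ge 1\mid k\equiv n\bmod 2\},\quad
 h(k):=\begin{cases}k+1&\text{if }n-m\text{ is even},\\ 2k+1&\text{if }n-m\text{ is odd}.\end{cases}
\]
Both exponents are even for $h=h(k)$, $k\in K$, so these wheels are non-zero.

\begin{Def}\label{def:omega}
For $k\in K$, let $\omega_k\in F^1\fp$ be a homogeneous element whose class modulo $F^2\fp$ is $\pm W_{h(k)}/2h(k)$.
The sign is fixed in \S\ref{ss:hom}.
If $m\ge 2$ we take $\omega_k$ to be this class itself.
\end{Def}

For long knots in odd dimensions, $\omega_1,\omega_3,\dotsc$ correspond to the wheels with $2,4,\dotsc$ legs which are familiar from finite type invariants.

\section{An action by derivations}\label{s:action}
Let $\LL$ be the free graded Lie algebra on $x$ and $y$, where $\abs{x}=n-m-2$ and $\abs{y}=n-2$.
Put $z:=x$ if $\abs{x}$ is even, and $z:=\frac{1}{2}[x,x]$ otherwise.
Then $z$ has even degree, and
\[
 y_k:=\ad_z^k(y)=\ad_x^{h(k)-1}(y)\qquad(k\in K).
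\]
We use the notation $y_j:=\ad_z^j(y)$ for all $j\ge 0$.

\begin{Def}
For $k\in K$, define $D_k\in\Der(\LL)$ by $D_k(x):=0$ and $D_k(y):=[y,y_k]$.
Let $\fw\subset\Der(\LL)$ be the Lie subalgebra generated by all the $D_k$.
\end{Def}

Derivations of the form $x\mapsto 0$, $y\mapsto[y,\psi]$ are closed under commutators, and the resulting bracket of the $\psi$'s is the \emph{Ihara bracket}.
The Lie algebra $\fw$ acts faithfully on the free Lie algebra on $z$ and $y$, so it depends only on the parity of $n$.
For even $n$ it is the subalgebra of the depth-graded motivic Lie algebra generated by the elements $\bar{\sigma}_{k+1}$ of depth one \cite{Brown}.

The aim of this section is the following.

\begin{thm}\label{thm:main}
The homology $H(\fg)$ vanishes in negative excess.
There is a homomorphism of graded Lie algebras $\Psi:H(\fg)\to\Der(\LL)$, which is zero in positive excess, such that
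\begin{enumerate}[(1)]
\item $\Psi(W_{h(k)})=\pm 2h(k)D_k$ for all $k\in K$,
\item $\Psi$ is injective on the span of the classes of excess zero with at least two hairs.
\end{enumerate}
\end{thm}

For fixed $g$ and $h$ the degree decreases as $e$ grows.
So the locus $e=0$ is a vanishing line, above which there is no homology.
We construct $\Psi$ and prove (1) in \S\ref{ss:hom}.
The vanishing and (2) are proved in \S\ref{ss:injective}.

\subsection{Graphs with external vertices}\label{ss:external}
Let $\calG(k)$ be the complex spanned by the $k$-graphs in which every connected component contains an external vertex.
Removing the external vertices cuts such a graph into \emph{pieces}.
An edge with both ends at external vertices is a piece, and so is a hair at an external vertex.
The half-edges of a piece which end at external vertices are its \emph{legs}.

Let $\calI(k)\subset\calG(k)$ be spanned by the graphs with exactly one piece.
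Then $\calG(k)=\Sym\,\calI(k)$, and the unit $1$ is the graph without edges.
We give $\calG(k)$ the coproduct for which $\calI(k)$ is primitive.
Then $\delta$ is a coderivation, so $\calI(k)[-1]$ (degrees lowered by one) is an $L_{\infty}$-algebra, as in \cite{SeveraWillwacher}.
Its differential is $\ell_1=\delta$.
For $j\ge 2$, the operation $\ell_j$ takes $j$ pieces and splits off, from one external vertex, a set of legs which contains at least one leg of each piece.

Every piece has $c\ge 1$.
The inequality $3V\le 2E$ shows that there are only finitely many pieces of each complexity.
Let $\calJ(k)\subset\calI(k)$ be spanned by the pieces which meet the vertex $k$.
It is closed under all the $\ell_j$, and $\calI(k)=\calI(k-1)\oplus\calJ(k)$ as complexes, where $\calI(0):=0$.

The next lemma is a variant of the computation of the homology of Kontsevich's operad of graphs \cite{LambrechtsVolic}.

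\begin{lem}\label{lem:pieces}
$H(\calJ(k))[-1]$ is the free graded Lie algebra on the hair $x_k$ at the vertex $k$ and the edges $y_{ik}$ joining $i$ to $k$, for $1\le i<k$.
In particular $H(\calI(k))$ is concentrated in excess $-1$, and $H(\calI(1))$ is concentrated in loop order $0$.
\end{lem}

\begin{proof}
Write $\Sym\,\calJ(k)=B\oplus C_1\oplus C_2$ as follows.
The space $B$ is spanned by $1$, $x_k$ and the $y_{ik}$.
In $C_1$ the vertex $k$ is univalent and adjacent to an internal vertex.
In $C_2$ it has valence at least two.
We have $\delta B=0$, $\delta C_1\subset C_1$ and $\delta C_2\subset C_1\oplus C_2$.
The component $C_2\to C_1$ of $\delta$ moves all the half-edges at $k$ to a new vertex.
It is an isomorphism, whose inverse contracts the edge at $k$.
Hence $B\hookrightarrow\Sym\,\calJ(k)$ is a quasi-isomorphism.

This is a map of dg coalgebras, which are connected for the grading by complexity, and the reduced coproduct of $B$ is zero.
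Now apply Quillen's cobar construction.
From the target we get a dg Lie algebra $L_{\infty}$-quasi-isomorphic to $\calJ(k)[-1]$, and from $B$ we get the stated free Lie algebra.

The generators have excess $-1$, and $\ell_2$ raises the sum of the excesses by one.
So all Lie words have excess $-1$.
The Lie words in $x_1$ have loop order $0$.
\end{proof}

\subsection{Trees}\label{ss:trees}
A piece is \emph{cyclic} if it contains a cycle which avoids the external vertices, and is a \emph{tree} otherwise.
Let $\ft(k)$ be the quotient of $\calI(k)[-1]$ by the cyclic pieces, the trees with an internal vertex of valence at least four, and the boundaries of the latter.
It is spanned by the trivalent trees, which have excess $-1$, modulo the IHX relation.
Write $\tau:\calI(k)[-1]\to\ft(k)$ for the projection.

The kernel of $\tau$ is an $L_{\infty}$-ideal.
Indeed all the $\ell_j$ preserve cycles, and for $j\ge 2$ they preserve vertices of valence at least four.
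The boundaries are then taken care of by the $L_{\infty}$-relations.
On $\ft(k)$ only $\ell_2$ is non-zero, so $\ft(k)$ is a graded Lie algebra.

We grade $\ft(2)$ by the number $u$ of legs at the vertex $2$.
The bracket of two trees is the sum of a part performed at the vertex $1$, in which the numbers $u$ add, and a part performed at the vertex $2$, in which their sum drops by one.
Hence $\ft(2)_{u=0}=\ft(1)$ acts by derivations on the Lie algebra $\ft(2)_{u\ge 1}/\ft(2)_{u\ge 2}$.

This last Lie algebra consists of trivalent trees rooted at the vertex $2$, modulo IHX, and its bracket joins the roots.
It is therefore free on $x_2$ and $y_{12}$.
We identify it with $\LL$ by $x=x_2$ and $y=y_{12}$.
By Lemma~\ref{lem:pieces}, the projection induces an isomorphism
\begin{equation}\label{eq:HJ}
 H(\calJ(2))[-1]\xrightarrow{\cong}\LL.
\end{equation}

For $T\in\ft(1)$, let $\rho T\in\LL$ be the sum of all the ways to move one leg of $T$ to the vertex $2$.
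The bracket of $T$ with $y_{12}$ joins one leg of $T$, the vertex $1$ and the vertex $2$ at a new trivalent vertex.
The tree $x_2$ does not meet the vertex $1$.
So the action of a homogeneous $T$ on $\LL$ is given by
\begin{equation}\label{eq:action}
 T\cdot x=0,\quad T\cdot y=\pm[y,\rho T].
\end{equation}

\subsection{The homomorphism}\label{ss:hom}
For $\gamma\in\fg$ and $\Gamma\in\calG(1)$, define $\gamma\cdot\Gamma$ by the formula \eqref{eq:graft}.
Here the degree of $\Gamma$ is raised by $m$, and free ends may also be attached to the external vertex.

\begin{lem}\label{lem:module}
This makes $\calG(1)$ a dg $\fg$-module, and $\fg$ acts by coderivations.
\end{lem}

\begin{proof}
The module axioms are checked in the same way as the axioms of the dg Lie algebra $\HGC_{m,n}$.
The Jacobi identity for \eqref{eq:graft} does not depend on the types of the vertices.
In $\delta(\gamma\cdot\Gamma)$, the only terms which do not occur in $\delta\gamma\cdot\Gamma\pm\gamma\cdot\delta\Gamma$ are those in which the attached end is split off together with exactly one other half-edge.
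If that half-edge belongs to an edge which is not a hair, the term cancels against the one from the other end of the edge, whether that end is internal or external.
If it belongs to a hair, the term cancels against one in which the roles of $\gamma$ and $\Gamma$ are exchanged.

Put $\hat{\gamma}:=\gamma\cdot 1\in\calI(1)$, the sum of all the ways to attach a free end of $\gamma$ to the external vertex.
The action of $\gamma$ is the sum of the multiplication by $\hat{\gamma}$ and of a derivation, which joins $\gamma$ to one of the pieces and thus preserves $\calI(1)$.
Both are coderivations.
\end{proof}

By Lemma~\ref{lem:module}, the Chevalley--Eilenberg complex
\[
 C_*(\fg;\calG(1))=\Sym(\fg[1]\oplus\calI(1))
\]
is a cofree cocommutative coalgebra whose differential is a coderivation.
Thus $\fe:=\fg\oplus\calI(1)[-1]$ is an $L_{\infty}$-algebra, graded by loop order.
Its differential sends $\gamma\in\fg$ to $\delta\gamma\pm\hat{\gamma}$.
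Consider the two projections
\[
 \fg\xleftarrow{\ p\ }\fe\xrightarrow{\ \tau\ }\ft(1),
\]
where $\tau$ is extended by zero on $\fg$.
The map $p$ is a strict $L_{\infty}$-morphism.
So is $\tau$, because $\hat{\gamma}$ and the graphs obtained by joining $\gamma$ to a piece are all cyclic.
This is where we use that $\fg$ has positive loop order.

The kernel of $p$ is acyclic in positive loop order by Lemma~\ref{lem:pieces}.
Hence $p_*$ is an isomorphism of Lie algebras there.

\begin{Def}
Define $\Phi:=\tau_*\circ p_*^{-1}:H(\fg)\to\ft(1)$.
Let $\Psi$ be the composite of $\Phi$ with the action \eqref{eq:action} of $\ft(1)$ on $\LL$.
\end{Def}

Both maps are homomorphisms of graded Lie algebras by construction.
Explicitly, let $\gamma$ be a cycle with loop order $g$, excess $e$ and $h$ hairs.
Choose $a\in\calI(1)$ of loop order $g$, with $h-1$ hairs and excess $e-1$, such that $\delta a=\hat{\gamma}$.
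Then
\begin{equation}\label{eq:Phi}
 \Phi(\gamma)=\pm\tau(a).
\end{equation}
This is zero unless $e=0$.
It is a combination of trees with $g+1$ legs and $h-1$ hairs.

\begin{proof}[Proof of Theorem~\ref{thm:main} (1)]
Let $h=h(k)$.
Let $W'$ be obtained from $W_h$ by attaching one free end to the external vertex.
The rotations preserve the orientation of $W_h$, so $\widehat{W_h}=hW'$, and $W'\ne 0$.
Let $T$ be obtained from $W'$ by contracting its leg.
It is a path with both ends at the external vertex, carrying $h-1$ hairs.
Only its external vertex can be split, so $\delta T=\pm W'$ and $\Phi(W_h)=\pm hT$.

Since $\delta T\ne 0$, the reflection of $T$ preserves its orientation.
The two legs thus contribute equally to $\rho T$, and $\rho T=\pm 2\,\ad_x^{h-1}(y)=\pm 2y_k$.
Now apply \eqref{eq:action}.
\end{proof}

We choose the sign in Definition~\ref{def:omega} so that the leading term of $\omega_k$ is sent to $D_k$.

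\subsection{Injectivity}\label{ss:injective}
For $k\ge 1$, let $\calN(k)\subset\calI(k)$ be spanned by the pieces which meet all the external vertices.
It is a direct summand of the complexes $\calJ(k)$ and $\calI(k)$.
Define
\[
 \partial:=\sum_{i=1}^k(-1)^i\partial_i:\calN(k)\to\calN(k+1),
\]
where $\partial_i$ replaces the vertex $i$ by two consecutive external vertices, and distributes its legs over them in all the ways which leave neither empty.
We have $\partial^2=0$ and $\partial\delta=\delta\partial$.
Let $\calN$ be the total complex.
It is finite-dimensional in each complexity.

Let $\calU(k)\subset\calN(k)$ consist of the combinations of pieces with all external vertices univalent, which are antisymmetric in the labels of these vertices.
Then $\delta\,\calU(k)\subset\calU(k)$ and $\partial\,\calU(k)=0$.

\begin{lem}\label{lem:HKR}
The inclusion $\bigoplus_k\calU(k)\to\calN$ is a quasi-isomorphism.
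\end{lem}

\begin{proof}
Filtering by the number of internal vertices, it is enough to consider $\partial$ alone.
Fix a piece with set of legs $\Lambda$, and forget where the legs end.
The corresponding summand is obtained from the complex spanned by the surjections $\Lambda\to\{1,\dotsc,k\}$ by taking coinvariants under the automorphisms of the piece, twisted by their action on its orientation.
The latter complex is the multilinear part of the cobar complex of the symmetric coalgebra on $\Lambda$.
Its cohomology is one-dimensional, and is represented by the antisymmetrized bijection.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Let $\gamma\in\fg$ be a cycle, homogeneous for $g$, $h$ and $e$.
Assume either that $e<0$, or that $e=0$, $h\ge 2$ and $\Psi(\gamma)=0$.
We show that $\gamma$ is a boundary.
This suffices, because $\Psi(\gamma)(y)$ has degree $g+1$ in $y$ and degree $h-1$ in $x$.

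Choose $a_1\in\calI(1)=\calN(1)$ with $\delta a_1=\hat{\gamma}$, as in \eqref{eq:Phi}.
Since $\partial\hat{\gamma}=0$, the element $\partial a_1\in\calN(2)$ is a $\delta$-cycle.
It has excess $e-1$.
We claim that it is a $\delta$-boundary.

If $e<0$, this follows from Lemma~\ref{lem:pieces}.
If $e=0$, the image of $\partial a_1$ under \eqref{eq:HJ} is $\pm\psi$, where $\psi:=\rho\,\tau(a_1)$.
By \eqref{eq:action} and the assumption, $[y,\psi]=0$.
Every word of $\psi$ in the tensor algebra contains $x$, because $h\ge 2$.
Suppose $\psi\ne 0$, and let $j$ be minimal such that a word of $\psi$ begins with $y^jx$.
Then $\psi y$ contains a word beginning with $y^jx$ and $y\psi$ does not, which contradicts $[y,\psi]=0$.
So $\psi=0$, and the claim follows from \eqref{eq:HJ}.

Write $\partial a_1=\delta a_2$ with $a_2\in\calN(2)$.
Then $\partial a_2\in\calN(3)$ is a $\delta$-cycle of excess $e-2\le -2$.
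By Lemma~\ref{lem:pieces} it equals $\delta a_3$ for some $a_3\in\calN(3)$, and we can continue in this way.
The process stops, since the complexity is fixed.
A signed sum of the $a_i$ exhibits $\hat{\gamma}$ as a boundary in $\calN$.

By Lemma~\ref{lem:HKR}, $\hat{\gamma}$ is already a boundary in $\calU(1)$.
Replacing the univalent external vertex by a free end gives, up to sign, a chain map from the part of $\calU(1)$ of positive loop order to $\fg$.
It sends $\hat{\gamma}$ to $\pm h\gamma$.
Hence $\gamma$ is a boundary.
\end{proof}

We now return to the embedding spaces.

\begin{cor}\label{cor:wheels}
There is a Lie algebra homomorphism $F^1\fp\to\Der(\LL)$ which sends $\omega_k$ to $D_k$.
If $m\ge 2$, it maps the subalgebra generated by the $\omega_k$ isomorphically onto $\fw$.
If $m=1$, a Lie polynomial in the $\omega_k$, homogeneous of length $r$, lies in $F^{r+1}\fp$ if and only if it vanishes on the $D_k$.
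\end{cor}

\begin{proof}
A bracket of $r$ of the wheels $W_{h(k)}$ has loop order $r$, excess zero and at least two hairs.
So the last two assertions follow from Theorems~\ref{thm:FTW} and~\ref{thm:main}, and so does the first one if $m\ge 2$.

Let $m=1$.
A graph in $\fg$ has degree $d=(n-3)c+g-e$.
In complexity $c$ and degree $d$, put $g_0:=d-(n-3)c$, so that $e=g-g_0$.
If $g_0\ge 1$, then $F^1\fp=F^{g_0}\fp$ in this bidegree by the vanishing in negative excess.
We define the map there as the projection to $F^{g_0}\fp/F^{g_0+1}\fp$ followed by $\Psi$.
If $g_0\le 0$ we define it to be zero.

The number $g_0$ is additive under the bracket.
If two elements have $g_0\le 0$ and $g_0'$ respectively, their bracket has filtration at least $1+\max(1,g_0')>g_0+g_0'$, and is sent to zero.
If $g_0,g_0'\ge 1$, the bracket is preserved because $\Psi$ preserves it.
\end{proof}

\section{Freeness, relations and the BV-structure}\label{s:free}
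Put $s:=(-1)^n$.
The elements $y_0,y_1,\dotsc$ generate a free associative subalgebra of the enveloping algebra of $\LL$.
They all have the parity of $n$, and so do the $D_k$.
Since $D_k$ commutes with $\ad_z$, we have
\begin{equation}\label{eq:Dk}
 D_k(y_j)=\sum_{i=0}^j\binom{j}{i}[y_i,y_{k+j-i}].
\end{equation}
In particular $D_k$ acts on the ring $A:=\Z\langle y_0,y_1,\dotsc\rangle$.

\subsection{Free subalgebras}\label{ss:free}

\begin{thm}\label{thm:free}
Let $S\subset K$.
Suppose that there is a prime $p$ dividing $\binom{b}{a}$ for all $a<b$ in $S$.
Then the classes $\omega_k$, $k\in S$, freely generate a free graded Lie subalgebra of $\fp$.

This applies to every subset with two elements, to $S=\{2,4,8,\dotsc\}$ if $n$ is even, and to $S=\{1,3,9,\dotsc\}$ if $n$ is odd.
\end{thm}

\begin{proof}
A free graded Lie algebra embeds in the free associative algebra.
So by Corollary~\ref{cor:wheels} it is enough to show that the composites $D_{k_1}\dotsm D_{k_r}$, with $k_i\in S$, are linearly independent operators on $A$.
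We prove this modulo $p$, which implies it over $\Q$.
(Reduction modulo a prime was used for a similar purpose by Deligne \cite{Deligne}.)

Write $i\preceq j$ if $\binom{j}{i}\not\equiv 0\bmod p$.
By Lucas' theorem, this means that each digit of $i$ in base $p$ is at most the corresponding digit of $j$.
Hence $\preceq$ is a partial order, and by assumption distinct elements of $S$ are incomparable.
Call $j\ge 0$ \emph{small} if there is no $a\in S$ with $a\preceq j$.
Let $J\subset A\otimes\F_p$ be the two-sided ideal generated by the $y_j$ with $j$ small.
Note that $y_0\in J$.

Modulo $p$, only the terms with $i\preceq j$ remain in \eqref{eq:Dk}.
If $j$ is small, then so are all these $i$.
Thus $D_k$ preserves $J$, and acts on $J/J^2$ compatibly with its structure of a bimodule over $(A\otimes\F_p)/J$.

Let $b\in S$, and let $i\preceq b$ be not small.
Then $a\preceq i\preceq b$ for some $a\in S$, and so $a=i=b$.
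Therefore
\[
 D_k(y_b)\equiv[y_b,y_k]=-s[y_k,y_b]\pmod J.
\]
We also have $D_k(y_0)=-s[y_k,y_0]$.

Let $A_S:=\F_p\langle y_b\mid b\in S\rangle$, and consider the free sub-bimodule $A_S\,y_0\,A_S$ of $J/J^2$.
We have shown that for $k\in S$ the operator $D_k$ preserves it, and acts on it as $-s\,\ad_{y_k}$.
It follows that the part of $D_{k_1}\dotsm D_{k_r}(y_0)$ lying in $A_S\,y_0$ is
\[
 (-s)^r\,y_{k_1}\dotsm y_{k_r}\,y_0.
\]
These elements are linearly independent, as required.

For $S=\{a<b\}$, take any prime factor of $\binom{b}{a}\ge 2$.
For the other two sets take $p=2$ and $p=3$ respectively.
\end{proof}

\begin{cor}\label{cor:wedge}
Let $X$ be $\Ebar$ or $\Efr{m,n}$, with the action of Theorem~\ref{thm:deloop} (1) or, if $n\ge 5$, with Budney's action.
There is a map of $(m+1)$-fold loop spaces
\[
 \Omega^{m+1}\Bigl(\bigvee_{i=1}^{\infty}S^{d_i}\Bigr)\to X,\qquad d_i>m+1,
\]
which is injective on rational homotopy and on rational homology.
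In particular $H_*(X)$ contains a free Poisson algebra on infinitely many generators, and the action does not extend to $\calC_{m+2}$.

For $n\ge 5$, the Samelson Lie algebra $\pi_*(\Top(n,m))\otimes\Q$ also contains a free graded Lie algebra on infinitely many generators.
\end{cor}

\begin{proof}
Take an infinite set $S$ as in Theorem~\ref{thm:free}.
Non-zero multiples of the $\omega_k$, $k\in S$, define a map to $M_{m,n}$ from a wedge of spheres of dimensions $h(k)(n-m-2)+m+1$.
The rational homotopy Lie algebra of the wedge is free on the spheres, so the map is injective on rational homotopy.

If a group $G$ acts on a space $Y$, the kernel of $\pi_*(Y)\to\pi_*(Y\hq G)$ is the image of $\pi_*(G)$ under the orbit map.
This image has trivial Whitehead products with all of $\pi_*(Y)$.
A free graded Lie algebra on at least two generators has trivial centre.
So our map stays rationally injective after passing to $M_{m,n}\hq O(n)$, to $V_{m,n}\hq O(n)$, or to $V_{m,n}\hq\Top(n)\simeq B\Top(n,m)$.

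The statements on homology follow from \S\ref{ss:deloop}.
The Poisson bracket of a $\calC_{m+1}$-action which extends to $\calC_{m+2}$ is zero.
\end{proof}

\subsection{Relations}\label{ss:relations}
Let $(c_{ab})_{a,b\in K}$ be rational numbers with $c_{ba}=-s\,c_{ab}$, which vanish unless $a+b=N-2$ for a fixed $N$.
Put $P(u,v):=\sum c_{ab}u^av^b$.

\begin{thm}\label{thm:cusp}
The element $\sum c_{ab}[\omega_a,\omega_b]$ is zero (if $m\ge 2$), or lies in $F^3\fp$ (if $m=1$), if and only if
\begin{equation}\label{eq:period}
 P(u,v)+P(v,-u-v)+P(-u-v,u)=0.
\end{equation}
The space of such relations has the same dimension as the space of cusp forms of weight $N$ for $\mathit{SL}_2(\Z)$.
\end{thm}

\begin{proof}
By Corollary~\ref{cor:wheels} we have to decide when the derivation $\sum c_{ab}[D_a,D_b]=2\sum c_{ab}D_aD_b$ vanishes on $y$.
For even $n$ this is the computation of Ihara and Takao \cite{Ihara,Schneps}; we do both parities at once.

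Represent the words $y_iy_j$ and $y_iy_jy_l$ by the monomials $u^iv^j$ and $u^iv^jw^l$.
By \eqref{eq:Dk}, $D_a(y_j)$ is represented by $(u+v)^j(v^a-su^a)$.
So $D_aD_b(y)$ is represented by
\[
 \bigl(w^b-s(u+v)^b\bigr)(v^a-su^a)+s\bigl((v+w)^b-su^b\bigr)(w^a-sv^a).
\]
We have $P(v,u)=-sP(u,v)$ and $P(-u,v)=P(u,-v)=sP(u,v)$.
Using these, the left hand side of \eqref{eq:period} equals
\[
 R(u,v):=P(u,v)+sP(v,u+v)-P(u,u+v),
\]
and $\sum c_{ab}D_aD_b(y)$ is represented by $R(v,w)-R(u,v)$.
This vanishes only if $R$ is constant, and then $R=0$ by homogeneity.

The symmetries of $P$ give $P(u,v)+P(v,-u)=0$.
Together with \eqref{eq:period}, this says that $P$ is a period polynomial of weight $N$.
For odd $n$ our polynomials are exactly the odd period polynomials.
For even $n$ they are the even period polynomials divisible by $uv$, which form a complement to $u^{N-2}-v^{N-2}$.
By the Eichler--Shimura theorem \cite{KohnenZagier}, both spaces have the stated dimension.
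\end{proof}

The first relations come from the cusp form of weight $12$.
They are
\begin{alignat*}{2}
 [\omega_8,\omega_2]-3[\omega_6,\omega_4]&=0&\quad&(n\text{ even}),\\
 4[\omega_9,\omega_1]-25[\omega_7,\omega_3]+21[\omega_5,\omega_5]&=0&&(n\text{ odd}),
\end{alignat*}
to be read modulo $F^3\fp$ if $m=1$.
To exclude an analogue of Budney's freeness theorem for $m=1$ we need exact relations.
These are supplied by the graphs with one hair, whose relation to Kontsevich's graph complex is well known \cite{TurchinWillwacher}.

\begin{prop}\label{prop:notfree}
The Lie algebra $\fp$ contains an infinite-dimensional abelian subalgebra.
The $\calC_{m+1}$-algebras $X$ of Corollary~\ref{cor:wedge} are not equivalent to free $(m+1)$-fold loop spaces $\Omega^{m+1}\Sigma^{m+1}Y$.
\end{prop}

\begin{proof}
Let $\GC_n$ be the complex of connected $0$-graphs without hairs.
Its homology is infinite-dimensional.
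For even $n$ this is shown in \cite{WillwacherGRT}, and for odd $n$ it follows by evaluating the $\mathfrak{sl}_2$ weight system on trivalent graphs.

For $\gamma\in\GC_n$, let $\gamma^{\dagger}\in\fg$ be the sum of all the ways to add a hair at a vertex.
This is a chain map up to sign.
In the other direction, send a graph with one hair, attached at a vertex of valence $j+1$, to $j-2$ times the graph without the hair (so to zero if $j=2$).
This is also a chain map, since $j-2$ is additive under the splitting of a vertex.
The composite is multiplication by $2g-2$, and $g\ge 2$ in $\GC_n$.
So the classes $\gamma^{\dagger}$ span an infinite-dimensional subspace of $H(\fg)$.

Let $\gamma\in\GC_n$ and $\Gamma\in\fg$ be cycles.
Let $\gamma\bullet\Gamma$ be the sum of all the ways to insert $\gamma$ into a vertex of $\Gamma$, reattaching the half-edges of that vertex to the vertices of $\gamma$.
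In $\delta(\gamma\bullet\Gamma)$, the terms of $\delta\gamma\bullet\Gamma$ and $\gamma\bullet\delta\Gamma$ add up to zero.
The terms which subdivide an edge other than a hair cancel in pairs.
There remain the terms in which $\gamma$ is joined by a single edge to a vertex of $\Gamma$, and those in which $\gamma$ is inserted in the middle of a hair.
Thus $\delta(\gamma\bullet\Gamma)=\pm[\gamma^{\dagger},\Gamma]$, and the classes $\gamma^{\dagger}$ commute with each other.

In complexity $c$, the graphs with one hair have the largest possible loop order $g=c$.
So the one-hair part of $H(\fg)$ is the direct sum of the last steps of the filtration of $\fp$ in the various complexities.
The inclusion of this sum into $\fp$ preserves brackets, also when $m=1$.
This proves the first assertion.

The kernel of the map from $\fp$ to the Lie algebra of the quotient by $O(n)$ is finite-dimensional, and so is $\fp$ in each degree.
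Hence in every case the $(m+1)$-fold delooping of $X$ has an infinite-dimensional abelian subalgebra in its rational homotopy Lie algebra.
For a suspension this Lie algebra is free, and so are all its subalgebras.
\end{proof}

\subsection{The BV-structure}\label{ss:BV}
Let $m=1$.
Sakai \cite[\S3]{SakaiBV} proved that Budney's product and bracket on $H_*(\Efr{1,n})$, together with the operation $\Delta$ induced by Hatcher's circle action, form a BV-algebra.
That is, $\Delta^2=0$ and
\begin{equation}\label{eq:BV}
 \Delta(ab)=\Delta(a)b+(-1)^{\abs{a}}a\Delta(b)+(-1)^{\abs{a}}[a,b].
\end{equation}
He also defined a string bracket on the $S^1$-equivariant homology.

\begin{thm}\label{thm:BV}
Let $n\ge 5$.
Every non-zero operation of the BV-operad acts non-trivially on $H_*(\Efr{1,n})$.
In particular $\Delta$ and the string bracket are non-zero.
\end{thm}

\begin{proof}
The homology of the identity component is $\Sym\,Q$, where $Q$ is the Lie algebra of primitives.
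We grade it by polynomial length; the bracket lowers the total length by one.
The operation $\Delta$ is a coderivation, because it comes from a circle action, and $\Delta(1)=0$ by \eqref{eq:BV}.
So $\Delta$ preserves $Q$.

By \cite{Getzler}, an $r$-ary operation of degree $q$ can be written as
\[
 G(v_1,\dotsc,v_r)=\sum_{\epsilon\in\{0,1\}^r}G_{\epsilon}(\Delta^{\epsilon_1}v_1,\dotsc,\Delta^{\epsilon_r}v_r),
\]
where $G_{\epsilon}$ is a multilinear Poisson operation with $q-\sum\epsilon_i$ brackets.
Suppose that $G\ne 0$, and choose $\epsilon$ with $G_{\epsilon}\ne 0$ for which the set $Z:=\{i\mid\epsilon_i=0\}$ is maximal.

By Corollary~\ref{cor:wedge}, $Q$ contains a free graded Lie algebra $\mathfrak{f}$ on homogeneous generators $a_1,b_1,\dotsc,a_r,b_r$.
Put $v_i:=a_ib_i$ and $c_i:=[a_i,b_i]$.
By \eqref{eq:BV}, $\Delta v_i$ is $\pm c_i$ plus terms of length two.
So the component of $G(v_1,\dotsc,v_r)$ of length $2r-q$ is obtained by replacing each $\Delta v_i$ by $\pm c_i$.
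It lies in $\Sym\,\mathfrak{f}$.

Choose a multihomogeneous basis of $\mathfrak{f}$ containing the $b_i$.
In the above component, consider the monomials which have $b_i$ as a factor for every $i\in Z$.
A summand $G_{\epsilon'}$ with $\epsilon'_i=1$ for some $i\in Z$ has no such monomial, because there $b_i$ occurs only inside brackets.
By the maximality of $Z$, only $G_{\epsilon}$ remains.
The Leibniz rule shows that it contributes
\[
 \pm G_{\epsilon}(t_1,\dotsc,t_r)\prod_{i\in Z}b_i,\qquad
 t_i:=\begin{cases}a_i&i\in Z,\\ c_i&i\notin Z.\end{cases}
\]
The $t_i$ involve disjoint sets of generators, and freely generate a free Lie algebra.
So this contribution is non-zero, and $G(v_1,\dotsc,v_r)\ne 0$.

The string bracket is defined by $\{\xi,\eta\}=\pm\mathrm{E}(\mathrm{M}(\xi)\mathrm{M}(\eta))$, where $\mathrm{E}$ and $\mathrm{M}$ are the maps of the Gysin sequence and $\mathrm{M}\circ\mathrm{E}=\Delta$.
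By \eqref{eq:BV},
\[
 \mathrm{M}\{\mathrm{E}(a),\mathrm{E}(b)\}=\pm\Delta(\Delta(a)\Delta(b))=\pm[\Delta(a),\Delta(b)].
\]
The right hand side is a non-zero BV-operation in $a$ and $b$, so it is non-zero for some $a$ and $b$.
\end{proof}

We have not determined the terms of higher loop order which may occur in Corollary~\ref{cor:wheels} for $m=1$.
We expect that they can be removed.

\begin{conj}
For $m=1$ and $n\ge 4$, the classes $\omega_k$ can be chosen so that they generate a Lie subalgebra of $\fp$ isomorphic to $\fw$.
\end{conj}

\end{document}
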